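\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\sd}{\,\triangle\,}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}

\title{The Optimal Regularity of the Singular Set\\ in Massari's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the singular set of a set in $\R^n$ with variational mean curvature in $L^p$, $8<p<\infty$, is $(n{-}8)$-rectifiable of class $C^{1,\alpha}$ with $\alpha=\frac{p-8}{p+1}$. This includes the range $p\le n$ and needs no hypothesis on tangent cones. Counterexamples show that neither the exponent nor the threshold $8$ can be improved.
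\end{abstract}

\tableofcontents

\section{Introduction}

Let $U\subseteq\R^n$ be open and $H\in L^1(U)$. A set $E$ has variational mean curvature $H$ in $U$ if it minimizes Massari's functional
\[
 \mathcal F_H^U(F):=P(F,U)-\int_{F\cap U}H\,dX
\]
among all $F$ with $F\sd E\Subset U$. We study the singular points of such sets.

For $H\in L^p(U)$ with $p>n$, Massari's theorem \cite{Mas} makes two assertions: $\partial E$ is a $C^{1,\alpha}$ hypersurface outside a singular set, and this set has dimension at most $n-8$. The exponent in the first assertion is now known. Schmidt and Sch\"utt \cite{SS} identified its optimal value
\[
 \alpha_{\rm opt}(n,p)=\frac{p-n}{p+1}
\]
and showed in \cite{SS2} that it is attained. The second assertion was extended to $p=n$ in \cite{AP} and to the Minkowski dimension in \cite{FMS}, but for unbounded $H$ it has, as far as we know, remained a statement on size alone. The exception is $n=8<p$, where singularities are isolated and have unique tangent cones \cite{ESV}. For $p<n$ Massari's theorem fails altogether.

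We show that the singular set obeys a regularity theorem of its own, in which the dimension $n$ is replaced by the codimension $8$. \emph{If $n\ge9$ and $H\in L^p(U)$ with $8<p<\infty$, then the singular set of $E$ is covered, up to an $\Hm^{n-8}$-null set, by countably many $(n{-}8)$-dimensional submanifolds of class $C^{1,\alpha}$, where}
\[
 \alpha=\alpha_{\rm opt}(8,p)=\frac{p-8}{p+1}\,,
\]
\emph{and the tangent cone is unique at $\Hm^{n-8}$-almost every singular point} (Theorem \ref{T:main}). The limit exponent is included, and $p$ may be far smaller than $n$. Both numbers are sharp. The conclusion is false for every larger $\alpha$, and for $p\le8$ the singular set need not be rectifiable at all (Theorem \ref{T:sharp}). The same proof applies to Tamanini's almost-minimizers \cite{Tam} and gives their singular set the H\"older exponent of their regular set. We make no claim on the dimension of the exceptional null set or on the finiteness of the measure.

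The closest earlier results concern minimal hypersurfaces. Simon \cite{Si95} proved that the singular set of an area-minimizing hypersurface is rectifiable, with almost everywhere unique tangent cones, and Naber and Valtorta \cite{NV20} proved that it has locally finite measure. These theorems use the first variation, which is not available for $H\in L^p$, and they yield submanifolds of class $C^1$. Simon's $C^{1,\alpha}$ theory \cite{Si93} assumes an integrability condition on the cone and the absence of gaps in the singular set. Gaps do occur, even for smooth metrics \cite{Si23,Liu}, and it is not known whether all minimizing cones in $\R^8$ are integrable, strictly stable, or strictly minimizing. We assume none of these properties.

Without integrability one cannot expect $E$ to approach its tangent cone at a power rate. We therefore measure the distance of $E$ from all cylinders $G\times\R^{n-8}$ over minimizers $G\subseteq\R^8$, conical or not, and prove that this distance decays like $r^\alpha$. That a singular set can be more regular than the rate of the blow-up suggests is familiar from the obstacle problem \cite{FS} and from mean curvature flow \cite{SWX}.

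There are two main difficulties. First, the distance might concentrate on the axis of the cylinder. The barrier arguments of \cite{ES,Sze} exclude this for quadratic cones. We use instead a stability inequality, valid for every minimizer in $\R^8$, together with a gluing construction (Section \ref{S:nc}). Second, if the cone is not strictly minimizing, the limiting Jacobi field may have a source on the axis. We show by a maximum principle across scales that this source is constant (Section \ref{S:opt}). In between, in Section \ref{S:rect}, we adapt the methods of \cite{NV17,NV20,Si95} to obtain plain rectifiability and uniqueness of tangent cones. The curvature $H$ enters only through a penalization in the style of \cite{CL}, which produces the exponent at once. Several proofs select a worst scale, as in \cite{Si97}.

For the counterexamples we bend the axis of the cylinder over the Simons cone along a rough curve. We obtain their curvature from a sub-calibration of the type used in \cite{DP,DM} and from the criterion \cite[Proposition 4.1]{SS}.

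\section{Preliminaries}

\subsection{General notation and overall assumptions}

\textbf{Basic notation.} We write $n=8+k$ with $k\ge1$ and $X=(x,y)\in\R^8\times\R^k$, and we identify $\R^k$ with $\{0\}\times\R^k$. Balls are denoted by $B_r$, $B^8_r$, $B^k_r$, and $Q_r:=B_r^8\times B_r^k$. For $F\subseteq\R^n$ we set $F_{X,r}:=(F-X)/r$ and $F_y:=\{x:(x,y)\in F\}$. The outer normal is $\nu=(\nu_x,\nu_y)$. Sets converge in $L^1_{\rm loc}$, and we pass to subsequences without mention. The deviation from minimality is
\[
 \Psi(F,\Omega):=P(F,\Omega)-\inf\{P(F',\Omega):F'\sd F\Subset\Omega\}\,,
\]
and $F$ is a \emph{minimizer} in $\Omega$ if this vanishes on bounded open subsets.

\medskip
\noindent\textbf{Singular points.} We call $\emptyset$, $\R^n$, and the half-spaces through $0$ \emph{flat}. A point $X\in U$ belongs to $\Sing E$ if the $L^1(B_1)$-distance of $E_{X,r}$ from the flat sets does not tend to $0$ as $r\to0$. For $p>n$ this is Massari's singular set $U\cap\partial E\setminus\partial^*E$. A set is \emph{$k$-rectifiable of class $C^{1,\alpha}$} if countably many $k$-dimensional $C^{1,\alpha}$ submanifolds cover it up to an $\Hm^k$-null set.

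\subsection{Almost minimality}

\begin{definition}[Almost minimal sets and $\alpha$-points]
A set $F$ is \emph{$\kappa$-almost minimal} in $\Omega$ if
\[
 P(F,\Omega)\le P(F',\Omega)+\kappa|F\sd F'|+\kappa^2\qquad\text{whenever }F'\sd F\Subset\Omega\,.
\]
It is \emph{$\kappa$-minimal} if this holds without the term $\kappa^2$. We call $X$ an \emph{$\alpha$-point} of $E$, with constant $M$, if $E_{X,r}$ is $Mr^\alpha$-almost minimal in $B_1$ for all $r\le1/M$.
\end{definition}

\begin{lemma}[Origin of the exponent]\label{L:exp}
If $E$ has variational mean curvature $H\in L^p(U)$, $8<p<\infty$, then $\Hm^k$-a.e.\ $X\in U$ is an $\alpha$-point for $\alpha=\frac{p-8}{p+1}$.
\end{lemma}

\begin{proof}
For $\Hm^k$-a.e.\ $X$ we have $\int_{B_r(X)}|H|^p=o(r^k)$. The set $E_{X,r}$ has curvature $rH(X+r\,\cdot)$, whose norm $h$ in $L^p(B_1)$ then satisfies $h^p\le r^{p-8}$ for small $r$. Put $\kappa:=h^{p/(p+1)}\le r^\alpha$. By the inequalities of H\"older and Young, the integral of the curvature over a set of volume $V$ is bounded in modulus by
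\[
 hV^{1-1/p}=(\kappa V)^{1-1/p}(\kappa^2)^{1/p}\le\kappa V+\kappa^2\,.\qedhere
\]
\end{proof}

\begin{lemma}[Regularization]\label{L:reg}
Let $F$ be $\kappa$-almost minimal in $\Omega$, $\kappa>0$, and let $\Omega'\Subset\Omega$ be open. Then there is a set $\tilde F$ which is $2\kappa$-minimal in $\Omega'$ and satisfies $|\tilde F\sd F|\le\kappa$.
\end{lemma}

\begin{proof}
Let $\tilde F$ minimize $P(F',\Omega)+2\kappa|F'\sd F|$ subject to $F'\sd F\subseteq\Omega'$. It is $2\kappa$-minimal in $\Omega'$, and $V=|\tilde F\sd F|$ satisfies $P(\tilde F,\Omega)+2\kappa V\le P(F,\Omega)\le P(\tilde F,\Omega)+\kappa V+\kappa^2$.
\end{proof}

We use the standard density estimates, compactness, and $\eps$-regularity for $\kappa$-minimal sets \cite{Mag}, and the fact that their generalized mean curvature is bounded by $\kappa$.

\medskip
\noindent\textbf{Linearization.} Let $\eps_i\to0$. Suppose that $F_i$ and $Z_i$ are $o(\eps_i)$-almost minimal in $\Omega$, that both converge to a minimizer $Z$, and that $|(F_i\sd Z_i)\cap\Omega|=O(\eps_i)$. Regularization changes these sets by volume $o(\eps_i)$. Afterwards, locally away from $\Sing Z$, their boundaries are normal graphs over $\partial Z$ of functions $f_i,z_i$, which tend to $0$ in $W^{2,q}$ for all $q<\infty$. The difference $f_i-z_i$ solves a linear elliptic equation with right-hand side $o(\eps_i)$. Hence $(f_i-z_i)/\eps_i$ converges in $C^1_{\rm loc}$ to a \emph{Jacobi field} $u$, that is, a solution of $\Delta u+|A|^2u=0$ on $\partial Z\setminus\Sing Z$. We abbreviate this whole situation by
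\[
 (F_i-Z_i)/\eps_i\to u\qquad\text{in }\Omega\,.
\]
Away from $\Sing Z$, the measures $\eps_i^{-1}1_{F_i\setminus Z_i}\,dX$ and $\eps_i^{-1}1_{Z_i\setminus F_i}\,dX$ then converge to $u_+\,d\Hm$ and $u_-\,d\Hm$, where $\Hm$ is the area measure of $\partial Z$. Integrals of Jacobi fields always refer to this measure.

\subsection{Cones and Jacobi fields}\label{S:cones}

Let $\K$ be the compact family of non-flat minimizing cones $K\subseteq\R^8$. The link $\Sigma=\partial K\cap\partial B_1$ is smooth and connected. Let $\psi_j$ be orthonormal eigenfunctions of $-\Delta_\Sigma-|A_\Sigma|^2$, with eigenvalues $\lambda_1<\lambda_2\le\dots$ and $\psi_1>0$. Set
\[
 \mu_j:=\sqrt{25/4+\lambda_j}\,,\qquad\gamma_j:=-\tfrac52+\mu_j\,.
\]
The functions $\nu\cdot\xi$, $\xi\in\R^8$, form an $8$-dimensional space of eigenfunctions with $\lambda_j=\gamma_j=0$. We arrange that it is spanned by the $\psi_j$ with $j$ in an index set $J$. We need two known facts.

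\begin{enumerate}
\item[(K1)] We have $0\le\mu_1\le\frac12$, and $\mu_1=\frac12$ only for the \emph{quadratic} cones, whose links are products of two spheres \cite{Sim,Per}.
\item[(K2)] Quadratic cones are isolated in $\K$ up to rotations. If an entire minimizer has a quadratic tangent cone $K$ at infinity, then it is a translate of $K$ or of a Hardt--Simon leaf. The boundary of a leaf is smooth, satisfies $|x\cdot\nu|\ge c(1+|x|)^{-2}$, and near infinity is the graph over $\partial K$ of $a|x|^{-2}+o(|x|^{-2})$, where $a\ne0$ determines the leaf \cite{HS,SiSo,ES}.
\end{enumerate}

By compactness we can thus fix $\delta\in(0,\frac14]$ such that
\begin{equation}\label{E:gap}
 \mu_1\le\tfrac12-2\delta\qquad\text{for all non-quadratic }K\in\K\,.
\end{equation}
A gap of this kind is also used in \cite{CMSW}.

For a Jacobi field $u$ on $\partial K\times\R^k$, the \emph{coefficients}
\[
 v_j(r,y):=r^{-\gamma_j}\int_\Sigma u(r\omega,y)\psi_j(\omega)\,d\omega
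\]
solve, with $\mu=\mu_j$, the equation
\begin{equation}\label{E:W}
 \partial_r^2v+\tfrac{1+2\mu}r\,\partial_rv+\Delta_yv=0\,.
\end{equation}
One solution is $\Phi_\mu(r):=\int_r^1s^{-1-2\mu}\,ds$. We call a solution \emph{regular} if it extends across $r=0$ as a real-analytic function which is even in $r$. By comparing power series, a regular solution is determined by its \emph{trace} $a=v(0,\cdot)$.

\begin{lemma}[Removable axis]\label{L:rem}
Let $v$ solve \eqref{E:W} on $(0,1)\times B_1^k$, with $\mu\ge0$ and $\int|v(r,y)|\,dy=o(\Phi_\mu(r))$ as $r\to0$. Then $v$ is regular, and for all $l\ge1$ and all functions $v_0=v_0(r)$ we have
\[
 \sup_{B^k_{1/2}}|\nabla^la|\le C(k,l,\mu)\iint|v-v_0|\,r^{1+2\mu}\,dr\,dy\,.
\]
\end{lemma}

\begin{proof}
After mollifying in $y$, the function $v$ and all its $y$-derivatives are locally uniformly $o(\Phi_\mu)$. By \eqref{E:W}, $r^{1+2\mu}\partial_rv$ has a limit at $r=0$, which must therefore vanish. So $\partial_rv=-r^{-1-2\mu}\int_0^rs^{1+2\mu}\Delta_yv\,ds$. Using this finitely many times, we find that $v$ is bounded and $\partial_rv=O(r)$. Thus $v$ is a finite-energy weak solution of $\dv(r^{1+2\mu}\nabla v)=0$ up to $r=0$. Such solutions obey interior estimates and are regular; see \cite{Si21}, and note that for $\mu=0$ they are harmonic functions on $\R^{2+k}$. By the divergence theorem they satisfy the mean value formula
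\[
 a(y)=\iint v(r,y')\,\chi\big(r^2+|y-y'|^2\big)\,r^{1+2\mu}\,dr\,dy'
\]
for normalized bump functions $\chi$. These properties persist when the mollification is removed. Differentiating the formula gives the estimate.
\end{proof}

\section{Non-concentration near cylinders}\label{S:nc}

\subsection{A stability inequality in eight dimensions}

For $S\subseteq\R^8$ we define
\[
 [S]:=\sup_{x\in\R^8,\ r>0}r^{-4-\delta}|S\cap B_r(x)|\,.
\]
It will be essential that the exponent exceeds $4$.

\begin{prop}[Stability]\label{P:stab}
Let $G$ be $\kappa$-minimal in $B^8_2$, and let $F$ satisfy $F\sd G\subseteq B_1^8$ and $P(F,B_2)\le P(G,B_2)+\kappa^2$. Then $[F\sd G]\le C\kappa$ with a universal constant $C$.
\end{prop}

\begin{proof}
\emph{Step 1. Blow-up.} Otherwise there are $F_i,G_i,\kappa_i$ with $\kappa_i=o(N_i)$, where $N_i:=[F_i\sd G_i]\ge|F_i\sd G_i|$. By submodularity of the perimeter, $F_i\cup G_i$ and $F_i\cap G_i$ are $o(N_i)$-almost minimal in $B_2$. Passing to one of these sets, and possibly to complements, we may assume $F_i\supseteq G_i$. The supremum $N_i$ is attained at some $x_i\in\overline B_1$ and $r_i\le1$. We rescale $B_{r_i}(x_i)$ to $B_1$ and put $\eps_i:=N_ir_i^{\delta-4}$. Since $4-\delta\ge\frac72$, the rescaled sets are $o(\eps_i)$-almost minimal, and
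\[
 |(F_i\setminus G_i)\cap B_1|=\eps_i\,,\qquad|(F_i\setminus G_i)\cap B_R(x)|\le\eps_iR^{4+\delta}\quad\text{for all }x,R\,.
\]
They converge to minimizers $F\supseteq G$ in a domain $\Omega$, which is a ball or $\R^8$. If $\eps_i\not\to0$, let $\sigma$ be Lebesgue measure on $F\setminus G$. If $\eps_i\to0$, then $(F_i-G_i)/\eps_i\to u\ge0$, and we let $\sigma=u\,d\Hm^7$. Singular points of $G$ are isolated, and by the last display no mass is lost there. In both cases,
\begin{equation}\label{E:sigma}
 \sigma(\overline B_1)>0\,,\qquad\sigma(B_R(x))\le CR^{4+\delta}\quad\text{for all }x,R\,.
\end{equation}

No component of the regular part of $\partial F$ or $\partial G$ is relatively compact, since its closure would be a compact stationary varifold. By unique continuation, $\sigma$ therefore vanishes in a ball as soon as it vanishes near the boundary sphere. Hence $\Omega=\R^8$, and $m(R):=R^{-8}\sigma(B_{2R}\setminus B_R)$ is positive for $R>1$.

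\medskip
\emph{Step 2. A Liouville argument.} By \eqref{E:sigma}, $F$ and $G$ have the same tangent cones at infinity. If one of them is flat, then $F$ and $G$ are parallel half-spaces or $u$ is a positive constant, contrary to \eqref{E:sigma}.

Suppose that one of them is quadratic. By (K2), $F\ne G$ would force $\sigma(B_R)\ge cR^5$ for large $R$, so we are in the case $\eps_i\to0$. Translate $G$ to standard position. If $G$ is a leaf, then \eqref{E:sigma} and Harnack's inequality give $u/|x\cdot\nu|\to0$ at infinity. As $|x\cdot\nu|$ is a positive Jacobi field, the maximum principle gives $u=0$. If $G$ is the cone, we use that a positive Jacobi field on all of $\partial K\setminus\{0\}$ has the form
\begin{equation}\label{E:pos}
 \big(a|x|^{-5/2+\mu_1}+b|x|^{-5/2-\mu_1}\big)\psi_1\,,\qquad a,b\ge0\,,
\end{equation}
because its first Fourier coefficient dominates all others. Then $\sigma(B_R)=a'R^5+b'R^4$, which contradicts \eqref{E:sigma} for large or for small $R$.

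In the remaining case, \eqref{E:sigma} provides radii $R_l\to\infty$ with $\lim m(2R_l)/m(R_l)\le2^{\delta-4}$. We rescale by $R_l$ and normalize by $m(R_l)$. Harnack's inequality yields in the limit a positive Jacobi field on a non-quadratic cone. By \eqref{E:pos} and \eqref{E:gap}, the limit of the quotients is at least $2^{-7/2-\mu_1}\ge2^{2\delta-4}$. This is a contradiction.
\end{proof}

\begin{lemma}[Perturbed boundary values]\label{L:dir}
Let $G_i\to K\in\K$ be minimizers in $B_4^8$, let $\eps_i\to0$, and let $f\in C^\infty(\Sigma)$. Then there are minimizers $G_i'$ in $B_1^8$ such that $[(G_i'\sd G_i)\cap B_1]=O(\eps_i)$ and $(G_i'-G_i)/\eps_i\to w$. The convergence is smooth up to $\partial B_1$, and $w=f$ on $\Sigma$.
\end{lemma}

\begin{proof}
Choose a smooth vector field which is supported near $\partial B_1$, tangent to $\partial B_1$, and equal to $f\nu$ on $\Sigma$. Flowing $G_i$ for time $\eps_i$ increases the perimeter by $O(\eps_i^2)$. Let $G_i'$ have least perimeter among the sets which agree with the deformed set outside $B_1$. Proposition \ref{P:stab} gives the first claim. The others follow from Allard's boundary regularity theorem \cite{All} and linear elliptic estimates.
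\end{proof}

\subsection{Estimates for slices}

We now compare a $\Lambda$-minimal set $F\subseteq\R^n$ with a cylinder $Z=G\times\R^k$ over a minimizer $G$. To obtain one-sided estimates at the same time, we let $S$ stand for either $F$ or $F\cup Z$.

Given $\tau>0$, let $\rho_0(x)$ be the supremum of all $r\le\tau$ such that $\partial G\cap B_r(x)$ is regular, or empty, with a normal which oscillates by at most $\frac1{100}$. The function $\rho_0$ is $1$-Lipschitz. By \cite{NV20} we have locally
\begin{equation}\label{E:NV}
 |\{\rho_0<r\}|\le Cr^8\qquad\text{for }r\le\tau\,,
\end{equation}
with $C$ independent of $G$. With a small dimensional constant $c_0$ we set
\[
 \rho(X):=c_0\rho_0(x)\,,\qquad m(X):=\rho(X)^{-n}\big|(S\sd Z)\cap B_{\rho(X)}(X)\big|\,.
\]

\begin{lemma}[Gluing at quadratic cost]\label{L:glue}
Let $\Omega\subseteq\R^n$ be bounded, open, and convex, and let $\Omega'$ be its $2\tau$-neighborhood. Suppose that $F$ is $\Lambda$-minimal in $\Omega'$, with $\Lambda\tau\le1$, and that $G$ is a minimizer in the projection of $\Omega'$. Then there is a set $S'$ with $S'=S$ in $\Omega$, $S'\sd Z\Subset\Omega'$, and
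\[
 P(S',\Omega')-P(Z,\Omega')\le C\int_{\{\dist(\cdot,\partial\Omega)<\rho\}}\Big(\frac{m^2}\rho+\Lambda^2\rho\Big)dX+\Lambda|(S\sd Z)\cap\Omega'|\,.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Good and bad balls.} The closed set $\{\rho=0\}$ is $\Hm^{n-1}$-null and can be ignored. Let $T:=\{X\notin\Omega:\dist(X,\Omega)\le\rho/10\}$. Cover $T$ by balls $b_l$ with centers $X_l\in T$ and radii $\rho_l/10$, where $\rho_l=\rho(X_l)$, such that the balls $4b_l$ have bounded overlap. Put
\[
 m_l:=\rho_l^{-n}|(S\sd Z)\cap4b_l|+\Lambda\rho_l\,.
\]
Then $\sum m_l^2\rho_l^{n-1}$ is bounded by a multiple of the integral in the statement. Call $b_l$ good if $m_l$ is below a small dimensional constant, and bad otherwise.

If $b_l$ is good, we claim that in $2b_l$ the set $S$ is the region below the normal graph over $\partial Z$ of a Lipschitz function $v$, with $|v|/\rho_l+|\nabla v|$ small and
\begin{equation}\label{E:cacc}
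 \int_{\partial Z\cap2b_l}\big(|\nabla v|^2+\rho_l^{-2}v^2\big)\le Cm_l^2\rho_l^{n-1}\,.
\end{equation}
For $S=F$ this follows from $\eps$-regularity and elliptic estimates. For $S=F\cup Z$ we argue by compactness. In the limit $m_l\to0$ we obtain minimizers $F\subseteq Z$ with $\partial Z$ regular. By the strong maximum principle, their boundaries are either disjoint in $3b_l$ or coincide along $\partial Z\cap3b_l$. So for small $m_l$ either $v=0$, or $v$ is the positive part of a function whose graph is a sheet of $\partial F$. In the latter case $v$ is a subsolution of a linear equation with right-hand side $O(\Lambda)$, and \eqref{E:cacc} follows from local boundedness and Caccioppoli's inequality.

\medskip
\emph{Step 2. Exchange.} Choose a cut-off function $\zeta$ with $|\nabla\zeta|\le C/\rho$, equal to $1$ where $\dist(\cdot,\Omega)\le\rho/30$ and to $0$ where $\dist(\cdot,\Omega)\ge\rho/15$. We define two sets $S'$ and $S''$. In the bad balls both equal $S$. Elsewhere, $(S',S'')=(S,Z)$ in $\Omega$ and $(S',S'')=(Z,S)$ outside $\Omega\cup T$, while in $T$ they are the regions below the graphs of $\zeta v$ and $(1-\zeta)v$. These definitions match along $\partial T$.

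The area element of a normal graph is a function of $(v/\rho,\nabla v)$ with bounded second derivatives. When we add the area elements for $\zeta v$ and $(1-\zeta)v$ and subtract those for $v$ and $0$, the constant and linear terms cancel. The remainder is controlled by \eqref{E:cacc}. Each bad ball causes an error of at most $C\rho_l^{n-1}\le Cm_l^2\rho_l^{n-1}$. Thus, with all perimeters taken in $\Omega'$,
\[
 P(S')+P(S'')\le P(S)+P(Z)+C\sum m_l^2\rho_l^{n-1}\,.
\]
It remains to note that $P(S)\le P(S'')+\Lambda|S\sd S''|$. This is clear for $S=F$. For $S=F\cup Z$ we have $S''\cup F=S$, and so $P(S)-P(S'')\le P(F)-P(F\cap S'')\le\Lambda|F\setminus S''|$.
\end{proof}

From now on $R_0:=32$.

\begin{prop}[Non-concentration]\label{P:nc}
Let $G$ be a minimizer in $B^8_{R_0}$, let $F$ be $\Lambda$-minimal in $B_{R_0}$ with $\Lambda\le1$, and put $V:=|(S\sd Z)\cap B_{R_0}|$. Then there is a function $e$ with $\|e\|_{L^2(B_1^k)}\le C(n)(V+\Lambda)$ and
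\[
 \Psi(S_y,B_1^8)\le e(y)^2\,,\qquad[(S_y\sd G)\cap B_1^8]\le e(y)\qquad\text{for a.e.\ }y\in B_1^k\,.
\]
In particular,
\begin{equation}\label{E:nc}
 |(S\sd Z)\cap Q_1\cap\{|x|<r\}|\le C(n)\,r^4(V+\Lambda)\qquad\text{for }r\le1\,.
\end{equation}
\end{prop}

\begin{proof}
Rescale so that the hypotheses hold in $B_4$ and the claim concerns $Q_{1/8}\subseteq B_{1/4}$. Consider the bounded function
\[
 I(s):=\int\big[((S\sd Z)\cap B_s)_y\big]^2\,dy\,.
\]
Let $\frac14\le s<s'\le1$ and $\tau\le(s'-s)/8$. We apply Lemma \ref{L:glue} with $\Omega=B_t$ and average over $s<t<(s+s')/2$. The averaging removes the factor $1/\rho$. For some $t$ we obtain a set $S'$ with
\[
 P(S',B_1)-P(Z,B_1)\le\frac C{s'-s}\Big(\int_{B_{s'-\tau}}m^2\,dX+V^2+\Lambda^2\Big)\,.
\]
Where $\rho_0=\tau$ we have $m\le C\tau^{-n}V$. Elsewhere, $m(X)$ is at most $C\rho^{\delta-4}$ times the mean value of $[((S\sd Z)\cap B_{s'})_{y'}]$ over $y'\in B_\rho^k(y)$. By \eqref{E:NV},
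\begin{equation}\label{E:m2}
 \int_{B_{s'-\tau}\cap\{\rho_0<\tau\}}m^2\,dX\le CI(s')\int_{B_1^8\cap\{\rho_0<\tau\}}\rho_0^{2\delta-8}\,dx\le C\tau^{2\delta}I(s')\,.
\end{equation}
The slices of $S'$ are competitors for $G$. The numbers $d(y):=P(S_y',B_2)-P(G,B_2)$ are therefore non-negative, and $\int d\,dy\le P(S',B_1)-P(Z,B_1)$. Proposition \ref{P:stab} gives $[S'_y\sd G]^2\le Cd(y)$. Hence
\begin{equation}\label{E:it}
 I(s)\le C\int d\,dy\le\frac C{s'-s}\Big(\tau^{2\delta}I(s')+\tau^{-2n}(V+\Lambda)^2\Big)\,.
\end{equation}
For $\tau=c(s'-s)^{1/(2\delta)}$ the coefficient of $I(s')$ is at most $\frac12$. The usual iteration lemma yields $I(\frac12)\le C(V+\Lambda)^2$. We use \eqref{E:it} once more, with $s=\frac14$ and $s'=\frac12$, and take $e=C\sqrt d$.
\end{proof}

Taking complements, we obtain \eqref{E:nc} for $S=F\cap Z$ as well. If $Z_i=G_i\times\R^k$ are minimizers converging to $K\times\R^k$ and $(F_i-Z_i)/\eps_i\to u$ in $B_{R_0}$, then \eqref{E:nc} shows that in $Q_1$ no mass is lost on the axis.

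\begin{lemma}[Improved cylinders]\label{L:real}
Let $R_1:=4R_0^2$, let $G_i\to K\in\K$ be minimizers in $B^8_{R_1}$, and let $Z_i=G_i\times\R^k$. Suppose that $(F_i-Z_i)/\eps_i\to u$ in $B^8_{R_1}\times B^k_T$ for every $T$, and that $u$ does not depend on $y$. Then there are minimizers $\hat G_i$ in $B_1^8$ with $|(F_i\sd(\hat G_i\times\R^k))\cap B_1|=o(\eps_i)$.
\end{lemma}

\begin{proof}
We regularize $F_i$ and put $e_i(y):=[((F_i)_y\sd G_i)\cap B_4]$. Since no mass is lost on the axis and $u$ is independent of $y$, Proposition \ref{P:nc} gives
\begin{equation}\label{E:ei}
 \limsup_{i\to\infty}\ \eps_i^{-2}\int_{B^k_1(y_0)}e_i^2\,dy\le C\qquad\text{with $C$ independent of }y_0\,.
\end{equation}
Lemma \ref{L:dir}, applied in $B_4^8$ with the boundary values of $u$, provides minimizers $G_i'$ whose limit $w$ satisfies $|u-w|\le C(4-|x|)$ near $\partial B_4^8$. For small $\tau$ and large $T$, we apply Lemma \ref{L:glue} to $S=F_i$ and $G_i'\times\R^k$ with $\Omega=B^8_{4-2\tau}\times B^k_t$, and we average over $T<t<T+1$.

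Along the lateral boundary $|x|=4-2\tau$ we have $\rho=c_0\tau$ and $m\le C\eps_i$ for large $i$. Moreover, $m$ vanishes there at distance more than $2\rho$ from $\partial K\times\R^k$. This part thus costs at most $C\tau T^k\eps_i^2$. The part along $|y|=t$ costs at most $C(\tau)T^{k-1}\eps_i^2$, by the computation \eqref{E:m2} together with \eqref{E:ei} and Lemma \ref{L:dir}. The terms containing $\Lambda$ are $o(\eps_i^2)$. Slicing as before, we get
\[
 \limsup_{i\to\infty}\ \eps_i^{-2}\,T^{-k}\int_{B_T^k}\Psi((F_i)_y,B_3^8)\,dy\le C\tau+\frac{C(\tau)}T\,.
\]
Given $\eta>0$, we can therefore fix $\tau$ and $T$ and find $y_i\in B_T^k$ such that $e_i(y_i)\le C\eps_i$ and the slice $(F_i)_{y_i}$ is $\eta\eps_i$-almost minimal in $B_3^8$. Regularize this slice in $B_2^8$, and replace it in $B_1^8$ by a minimizer $\hat G_i$ with the same boundary values. By Proposition \ref{P:stab} this changes it by volume at most $C\eta\eps_i$. Finally, $F_i$ and $(F_i)_{y_i}\times\R^k$ differ in $B_1$ by volume $o(\eps_i)$, since both have the limit $u$ and neither loses mass on the axis. As $\eta$ is arbitrary, the claim follows.
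\end{proof}

\section{Rectifiability and uniqueness of tangent cones}\label{S:rect}

In this section and the next, $E$ has locally finite perimeter in $U$, and $\alpha\in(0,1)$ and $M$ are fixed. We write $\mathcal S$ for the Borel set of singular $\alpha$-points with constant $M$.

\subsection{Monotonicity and rectifiability}

Let $\varphi(s):=(400-s^2)_+^2$, $\theta(F):=\int_{\partial^*F}\varphi(|\cdot|)\,d\Hm^{n-1}$, and $\theta(X,r):=\theta(E_{X,r})$. Set $r_j:=2^{-j}$. For $X\in\mathcal S$ and large $j$, let $F=F^{X,j}$ be a regularization of $E_{X,r_j}$ in $B_{100}$. Consider $Y\in B_{2r_j}(X)$ and $\bar Y:=(Y-X)/r_j$.

Exchanging $F$ and $E_{X,r_j}$ in the balls $B_s(\bar Y)$ and integrating in $s$, we find $|\theta(F_{\bar Y,t})-\theta(Y,tr_j)|\le Cr_j^\alpha$ for $\frac1{16}\le t\le2$. Since $-\varphi'(s)\ge cs$ on $[0,10]$, the monotonicity formula for $F$ gives
\begin{equation}\label{E:mon}
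 r_j^\alpha+\int_{\partial F\cap B_8}\big(\nu\cdot(z-\bar Y)\big)^2\,d\Hm^{n-1}(z)\le CW_j(Y)\,,
\end{equation}
where $W_j(Y):=\theta(Y,2r_j)-\theta(Y,r_j)+C_1r_j^\alpha$ and $C_1$ is large. Consequently $\theta(X,0):=\lim\theta(X,r_j)$ exists, and
\[
 S_j(X):=\sum_{l>j}W_l(X)=\theta(X,r_j)-\theta(X,0)+C_2r_j^\alpha
\]
decreases to $0$. Moreover, since $\nu\cdot z$ is the normal velocity of dilation,
\begin{equation}\label{E:dil}
 |(E_{X,r}\sd E_{X,r_j})\cap B_1|\le CW_j(X)^{1/2}\qquad\text{for }r_j\le r\le2r_j\,.
\end{equation}
All blow-ups at $X$ are thus minimizing cones with the same density. As $X$ is singular, none of them is flat.

\begin{prop}[Rectifiability]\label{P:rect}
The set $\mathcal S$ is a countable union of bounded $k$-rectifiable Borel sets $A$ which satisfy $\Hm^k(A\cap B_r(X))\le Cr^k$ for all balls.
\end{prop}

\begin{proof}
We follow \cite{NV17}. A non-flat minimizing cone is translation invariant in at most $k$ independent directions. By compactness, the matrix $\int_{\partial F\cap B_1}\nu\otimes\nu$ therefore has eight eigenvalues above a constant $c>0$ once $E_{X,r_j}$ is close to such a cone and $j$ is large. Fix a small $\eta>0$. We split $\mathcal S$ into countably many Borel sets $A$ such that, for some $j_0$, this holds on $A$ for $j\ge j_0$, $S_{j_0}\le\eta$ on $A$, and $\operatorname{diam}A\le r_{j_0}/1000$.

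Let $X\in A$ and $j>j_0$. Choose $Y'\in A\cap B_{2r_j}(X)$ where $W_j$ is minimal up to a factor $2$. Let $L$ be the affine plane through $Y'$ spanned by the $k$ lowest eigenvectors. Applying \eqref{E:mon} to $Y$ and $Y'$ gives $\dist(Y,L)^2\le Cr_j^2W_j(Y)$ for $Y\in A\cap B_{2r_j}(X)$. For every finite measure $\sigma$ on $A$ and $r_j\le r\le2r_j$ we infer
\[
 \beta_\sigma(X,r)^2:=\inf_Lr^{-k-2}\int_{B_r(X)}\dist(Y,L)^2\,d\sigma(Y)\le Cr^{-k}\int_{B_r(X)}W_j\,d\sigma\,.
\]
If $\sigma(B_t)\le Dt^k$ on all balls with $t\le2r$, Fubini's theorem then gives
\begin{equation}\label{E:carl}
 \int_{B_r}\int_0^r\beta_\sigma(X,t)^2\,\frac{dt}t\,d\sigma(X)\le CD^2\eta\,r^k\,.
\end{equation}

Take first $\sigma=s^k\sum\delta_{X_l}$ for a $2s$-separated subset of $A$. Here only radii $t\ge s$ matter. The discrete Reifenberg theorem \cite[Theorem 3.4]{NV17} states that $\sigma(B_R)\le D(n)R^k$, provided that the left-hand side of \eqref{E:carl} is at most $c(n)r^k$ for all balls $B_r\subseteq B_{2R}$. If the conclusion holds for radii in $[s,R/2]$, then it holds with $CD(n)$ in place of $D(n)$ for radii up to $4R$. For small $\eta$, \eqref{E:carl} and the theorem then give it for radii up to $R$. By induction, and letting $s\to0$, we obtain the bound on $\Hm^k$. Now \eqref{E:carl} for the restriction $\sigma$ of $\Hm^k$ to $A$ shows that $\int_0^1\beta_\sigma(X,t)^2\,dt/t$ is finite almost everywhere. By \cite{AT} this implies rectifiability.
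\end{proof}

\subsection{Uniqueness almost everywhere}

The next lemma is a version of an estimate of Simon \cite{Si95}.

\begin{lemma}[{\L}ojasiewicz inequality]\label{L:loj}
There are $\vartheta\in(0,1)$ and $\eps_0,C>0$ as follows. If $F$ is $\Lambda$-minimal in $B_8$ and $\Lambda+|(F\sd(K\times\R^k))\cap B_8|\le\eps_0$ for some $K\in\K$, then
\[
 |\theta(F_{0,1/16})-\theta(K\times\R^k)|\le C\eta^{1+\vartheta}\,,\qquad\eta^2:=\Lambda+\int_{\partial F\cap B_8}\big((\nu_x\cdot x)^2+|\nu_y|^2\big)\,.
\]
\end{lemma}

\begin{proof}
Write $r=|x|$. All functions of $(r,y)$ in this paragraph are smooth, even in $r$, and supported in $Q_2$. The first variation along the field $(g(r,y)x,h(r,y))$ gives
\[
 \int_{\partial F}\big(7g+r\partial_rg+\dv_yh\big)=O(\eta^2)\,.
\]
Every $f(r,y)$ with $\iint fr^6\,dr\,dy=0$ has the form of this integrand. Hence $\theta(F_{0,1/16})=\int_{\partial F}f_0+O(\eta^2)$ for a fixed function $f_0(r,y)$ supported in $\{1<r<2,\ |y|<1\}$. For the cone the same holds without error.

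Near the support of $f_0$, the boundary $\partial F$ is a graph over $\partial K\times\R^k$ which is small in $W^{2,q}$. Relatively compact smooth domains in the regular part of the cone are strictly stable. By the implicit function theorem there is thus a minimal graph $N$ at $C^1$-distance $O(\Lambda)$ from $\partial F$. On $N$ the functions $\nu\cdot X$ and $\nu_y$ are Jacobi fields, so their interior $C^1$ norms are $O(\eta)$. It follows that the links $\Sigma_{r,y}:=\{\omega\in\partial B^8_1:(r\omega,y)\in N\}$ have mean curvature $O(\eta)$. They are smoothly close to $\Sigma$, and the {\L}ojasiewicz--Simon inequality \cite[Theorem 3]{Si83} gives $|\Hm^6(\Sigma_{r,y})-\Hm^6(\Sigma)|\le C\eta^{1+\vartheta}$. By the coarea formula,
\[
 \int_{\partial F}f_0=\iint f_0\,r^6\,\Hm^6(\Sigma_{r,y})\,dr\,dy+O(\eta^2)\,,
\]
and the claim follows. The constants are uniform because $\K$ is compact.
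\end{proof}

\begin{prop}[Uniqueness of tangent cones]\label{P:uni}
Let $A$ be as in Proposition \ref{P:rect}. For $\Hm^k$-a.e.\ $X\in A$, the sets $E_{X,r}$ converge as $r\to0$ to a rotation of some $K\times\R^k$, $K\in\K$, whose axis is the approximate tangent plane $L_X$ of $A$.
\end{prop}

\begin{proof}
Suppose that $S_j(X)=O(j^{-a})$ for a.e.\ $X\in A$. This is true for $a=0$, and we shall improve the exponent. Up to a null set, $A$ is exhausted by compact sets $A'$ on which this bound and the convergence $S_j\to0$ are uniform. Let $X\in A'$ be a point where $A'$ has the approximate tangent plane $L_X$. By \eqref{E:mon}, every blow-up at $X$ is a cone about each point of $L_X\cap B_2$. It is therefore a cylinder with axis $L_X$ over a cone in $\K$.

Let $e_1,\dots,e_k$ be an orthonormal basis of $L_X$, and fix a small $c>0$. For large $j$ we can choose points $Y_l\in A'\cap B_{cr_j}(X+r_je_l)$ with
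\[
 W_j(Y_l)\le C\,\overline W_j(X)\,,\qquad\overline W_j(X):=r_j^{-k}\int_{A'\cap B_{2r_j}(X)}W_j\,d\Hm^k\,.
\]
We apply Lemma \ref{L:loj} to $F^{X,j}$, with the span of the vectors $Y_l-X$ as axis. By \eqref{E:mon} we obtain $S_{j+4}^{2/(1+\vartheta)}\le C(W_j+\overline W_j)$ at $X$. Hence, for large $N$,
\[
 N\,S_{2N+4}(X)^{2/(1+\vartheta)}\le C\sum_{N<j\le2N}\big(W_j(X)+\overline W_j(X)\big)\,.
\]
The integral of the right-hand side over $A'$ is at most $C\int_{A'}S_N=O(N^{-a})$. By the Borel--Cantelli lemma along $N=2^l$, we get $S_j=O(j^{-a'})$ a.e.\ for every $a'<\frac12(1+a)(1+\vartheta)$.

The fixed point of this improvement is $\frac{1+\vartheta}{1-\vartheta}>1$, so after finitely many steps we reach some $a>1$. Then $\sum_jW_j^{1/2}\le C+\sum_l(2^lS_{2^l})^{1/2}<\infty$, and \eqref{E:dil} gives the convergence.
\end{proof}

\section{\texorpdfstring{Optimal $C^{1,\alpha}$}{Optimal C1,alpha} rectifiability}\label{S:opt}

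Fix a set $A$ from Proposition \ref{P:rect}. By Egorov's theorem, $A$ is exhausted up to a null set by compact sets $A_0$ on which the convergence in Proposition \ref{P:uni} is uniform. On $A_0$ the tangent cone and its axis are continuous. In turn, $A_0$ is exhausted by compact sets $A_1$ on which
\[
 \sup_{Y\in L_X\cap B_1}\dist\big(Y,(A_0)_{X,r}\big)\to0\qquad\text{uniformly as }r\to0\,.
\]
We fix $A_0$, $A_1$, and a point $X_0\in A_1$ at which $A_1$ has the approximate tangent plane $L_{X_0}$. Almost every point of $A_1$ qualifies. After a rotation the tangent cone at $X_0$ is $\bC=K\times\R^k$. For every sequence $r_i\to0$ we then have the following.

\begin{enumerate}
\item[(A)] If $A_0\ni X_i\to X_0$, then $E_{X_i,r_i}\to\bC$.
\item[(B)] If $A_1\ni X_i\to X_0$, then each point of $\R^k$ is a limit of points of $(A_0)_{X_i,r_i}$.
\item[(C)] Each point of $\R^k$ is a limit of points of $(A_1)_{X_0,r_i}$.
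\end{enumerate}

Our aim is to estimate the \emph{cylindrical excess}
\[
 D(X,r):=\inf_Z|(E_{X,r}\sd Z)\cap B_1|\,,
\]
where $Z$ ranges over all rotations of cylinders $G\times\R^k$ with $G$ a minimizer in $B_1^8$.

We shall use repeatedly that \emph{two such cylinders which are close to $\bC$ and differ by volume $\eps$ have axes at an angle $O(\eps)$}. Indeed, their normals are $O(\eps)$-close on a fixed regular region, and the normals of $K$ span $\R^8$. Tilting the axis by an angle $O(\eps_i)$ changes a limiting Jacobi field by $\nu\cdot By$, where $B\colon\R^k\to\R^8$ can be any linear map. In other words, it adds linear functions of $y$ to the coefficients with $j\in J$.

\subsection{Preparatory lemmas}

Given $\eps_i\to0$, we say that sets $F_i$ are \emph{anchored} at points $Y_i$ if two conditions hold. First, $(F_i)_{Y_i,t_i}\to\bC$ for every sequence $t_i\in(0,1]$. Second, there are $\kappa_i=o(\eps_i)$ such that $(F_i)_{Y_i,t}$ is $\kappa_i$-almost minimal in $B_1$ for all $t\le1$.

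\begin{lemma}[No cylinder separates two singularities]\label{L:max}
Let $F_i'$ and $F_i''$ be anchored at points $Y_i'\to0$ and $Y_i''\to0$, and let $Z_i=G_i\times\R^k$ with minimizers $G_i$ in $B_1^8$. Suppose that $(F_i'-Z_i)/\eps_i\to u'$ and $(F_i''-Z_i)/\eps_i\to u''$ in $B_{1/2}$. Then $u'>0>u''$ is impossible.
\end{lemma}

\begin{proof}
\emph{Step 1. Positivity persists.} Assume $u'>0>u''$. Let $O:=B_{1/2}\cap\{|x|>\frac14\}$ and
\[
 p_i(t):=|(Z_i\setminus F_i')_{Y_i',t}\cap B_1|\,,\qquad q_i(t):=|(F_i'\setminus Z_i)_{Y_i',t}\cap O|\,.
\]
For a small fixed $t_0$ we have $q_i(t_0)\ge c\eps_i$ and, by \eqref{E:nc}, $p_i(t_0)=o(\eps_i)$. Let $\lambda$ be small and $C_*$ large, both depending only on $\bC$. Let $s_i'$ be the first of the radii $s=t_0,\lambda t_0,\lambda^2t_0,\dots$ at which one of the inequalities
\begin{equation}\label{E:pers}
 q_i(\lambda s)\ge2q_i(s)\,,\qquad p_i(\lambda s)\le\tfrac12p_i(s)+C_*\kappa_i
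\end{equation}
fails. It exists because $q_i$ is bounded. Then
\begin{equation}\label{E:pq}
 q_i(s_i')\ge c\eps_i\,,\qquad\sup_{[s_i',t_0]}p_i=o(\eps_i)\,.
\end{equation}

We claim that no subsequence of $(Z_i)_{Y_i',s_i'}$ converges to $\bC$ in $B_1$. Suppose one does. Regularize $(F_i')_{Y_i',s_i'}$, and divide the difference of the graph functions by $q_i(s_i')$. By \eqref{E:pq} the negative parts tend to $0$. Harnack's inequality then gives convergence to a positive Jacobi field $v$ on the regular part of $\partial\bC\cap B_{3/4}$, with $\int_Ov=1$.

The function $v$ is superharmonic, whereas $|x|^{-5}$ and $h:=(a^2+|x|^2)/7-|y|^2/k$ are harmonic on $\partial\bC$. For small $a$, the minimum principle on $\{|x|<a,\ |y|<\frac12\}$, applied to $v+\eta|x|^{-5}-ch$ with $\eta\to0$, gives $v\ge ch$. Thus $v\ge c$ near $0$, and
\[
 \frac{q_i(\lambda s_i')}{q_i(s_i')}\to\lambda^{-n}\int_{\lambda O}v\ge\frac c\lambda>2\,.
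\]
Moreover, for each $r>0$ and large $i$, the regularized set contains the cylinder in $B_\lambda\cap\{|x|\ge r\}$. The one-sided form of \eqref{E:nc} gives $p_i(\lambda s_i')\le C\lambda^{-n}(r^4p_i(s_i')+\kappa_i)$. For small $r$, both inequalities \eqref{E:pers} therefore hold at $s_i'$. This contradiction proves the claim. In particular $s_i'\to0$.

\medskip
\emph{Step 2. Comparison of the two points.} Passing to complements, we obtain radii $s_i''$ with the corresponding properties for $F_i''$. Let $x_i',x_i''$ be the $\R^8$-components of $Y_i',Y_i''$, and let $t_i:=\max\{s_i',s_i'',|x_i''-x_i'|\}\to0$. We may assume that $(Z_i)_{Y_i',t_i}\to Z$ and $(x_i''-x_i')/t_i\to\xi$. From \eqref{E:pq} and its counterpart we get
\[
 \bC+(\xi,0)\subseteq Z\subseteq\bC\,.
\]
By scaling, $K+t\xi\subseteq K$ for all $t>0$, so $\nu\cdot\xi\le0$ on $\Sigma$. Since $\nu\cdot\xi$ is orthogonal to $\psi_1$, this forces $\xi=0$. Then $Z=\bC$, and $t_i$ equals $s_i'$ or $s_i''$ for large $i$. This contradicts Step 1.
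\end{proof}

For the rest of this subsection we assume
\begin{equation}\label{E:set}
 A_1\ni X_i\to X_0\,,\qquad r_i\to0\,,\qquad\eps_i\to0\,,\qquad r_i^\alpha=o(\eps_i)\,.
\end{equation}
We write $F_i$ for the image of $E_{X_i,r_i}$ under rotations which tend to the identity.

\begin{lemma}[The source is constant]\label{L:src}
Let $Z_i=G_i\times\R^k$ with minimizers $G_i$ in $B^8_{R_0}$, and let $(F_i-Z_i)/\eps_i\to u$ in $B_{R_0}$. Then, in $Q_1$, the coefficients $v_j$ of $u$ are regular for $j\ge2$, and $v_1-b\,\Phi_{\mu_1}$ is regular for some constant $b$.
\end{lemma}

\begin{proof}
\emph{Step 1. Asymptotics on slices.} Write $\mu=\mu_1$ and $\Phi=\Phi_\mu$. Let $\tilde F_i$ be a regularization of $F_i$, and let $e_i$ be the sum of the functions which Proposition \ref{P:nc} provides for $\tilde F_i$ and $\tilde F_i\cup Z_i$. By Fatou's lemma, $e:=1+\liminf e_i/\eps_i$ belongs to $L^2(B_1^k)$.

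Let $\mathcal Q$ be the second variation form of $\partial K$, and let $\phi$ be smooth with compact support in $\partial K\cap B_1\setminus\{0\}$. We add $t\eps_i\phi$ to the graph function of the slice $(\tilde F_i)_y$. As $\partial G_i$ is stationary, we find in the limit
\[
 t\,\mathcal Q(u(\cdot,y),\phi)+\tfrac12t^2\mathcal Q(\phi,\phi)\ge-e(y)^2\qquad\text{for all }t\in\R\,.
\]
For $\phi=r^{\gamma_1}\chi(r)\psi_1$ this says that
\[
 \Big(\int_0^1\partial_rv_1\,\chi'\,r^{1+2\mu}\,dr\Big)^2\le2e(y)^2\int_0^1(\chi')^2\,r^{1+2\mu}\,dr\,.
\]
So there is a number $b(y)$ such that $\partial_rv_1+b(y)r^{-1-2\mu}$ has norm at most $\sqrt2e(y)$ in $L^2(r^{1+2\mu}dr)$. Since $u$ is bounded for $\frac12\le r\le1$, integration gives
\begin{equation}\label{E:v1}
 |v_1(r,y)-b(y)\Phi(r)|\le Ce(y)\big(1+\Phi(r)^{1/2}\big)\,,\qquad|b|\le Ce\,.
\end{equation}
The same argument applies to $\tilde F_i\cup Z_i$ and $u_+$. Since $|u|=2u_+-u$ and $\psi_1>0$,
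\begin{equation}\label{E:absu}
 \int_\Sigma|u(r\omega,y)|\,d\omega\le Ce(y)\,r^{\gamma_1}\big(1+\Phi(r)\big)\,.
\end{equation}
For $j\ge2$ we have $\mu_j>\mu$, so $v_j$ is regular by \eqref{E:absu} and Lemma \ref{L:rem}. By \eqref{E:v1} and the same lemma, it remains to show that $b$ is constant almost everywhere.

\medskip
\emph{Step 2. A second blow-up.} Suppose it is not. Then there are Lebesgue points $y',y''$ of $b$ and $e$ with $b':=b(y')>b'':=b(y'')$. By Fatou's lemma on $B_1^k\times B_1^k$, we can also arrange that $e_i(y')+e_i(y'')=O(\eps_i)$ along a subsequence. Put
\[
 g(\lambda):=\lambda^{\gamma_1-1}\Phi(\lambda)\,,\qquad\phi_0:=|x|^{-5/2-\mu}\psi_1\,.
\]
Note that $\lambda^{-7/2}=o(g(\lambda))$ as $\lambda\to0$, also when $\mu=0$. By \eqref{E:absu}, the Jacobi fields $u(\lambda x,y'+\lambda y)/(\lambda g(\lambda))$ are bounded in $L^1$ on bounded sets. By Step 1 they converge to $b'\phi_0$. The same holds at $y''$.

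We now let $\lambda_i\to0$ sufficiently slowly and set
\begin{gather*}
 \bar\eps_i:=\eps_ig(\lambda_i)\,,\qquad\bar G_i:=G_i/\lambda_i\,,\\
 F_i':=(F_i)_{(0,y'),\lambda_i}\,,\qquad F_i'':=(F_i)_{(0,y''),\lambda_i}\,.
\end{gather*}
Then $(F_i'-\bar G_i\times\R^k)/\bar\eps_i\to b'\phi_0$, and likewise for $F_i''$. By (A) and (B), both sequences are anchored at points tending to $0$.

The rescaled slices $(\tilde F_i)_{y'}/\lambda_i$ deviate from minimality by at most $C\eps_i^2\lambda_i^{-7}=o(\bar\eps_i^2)$. Their regularizations $G_i'$ are thus $o(\bar\eps_i)$-minimal in $B_2^8$, and $(G_i'-\bar G_i)/\bar\eps_i\to b'\phi_0$ away from $0$.

\medskip
\emph{Step 3. A separating cylinder.} Lemma \ref{L:dir} provides minimizers $\hat G_i$ in $B_1^8$ with $(\hat G_i-\bar G_i)/\bar\eps_i\to w$ and $w=\frac12(b'+b'')\phi_0$ on $\Sigma$. Near $\partial B_1$ we have $\hat G_i\subseteq G_i'$. The minimality of $\hat G_i$ and submodularity give $P(\hat G_i\cup G_i',B_1)\le P(G_i',B_1)$. By Proposition \ref{P:stab}, $|(\hat G_i\setminus G_i')\cap B_1|=o(\bar\eps_i)$, and so $w\le b'\phi_0$. In the same way $w\ge b''\phi_0$. Both inequalities are strict by the strong maximum principle. Hence the cylinders $\hat G_i\times\R^k$ contradict Lemma \ref{L:max}.
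\end{proof}

We denote the traces of the regular functions in Lemma \ref{L:src} by $a_j$. Now suppose, in addition to \eqref{E:set}, that
\begin{equation}\label{E:om}
 \limsup_{i\to\infty}D(X_i,tr_i)/\eps_i\le\omega(t)<\infty\qquad\text{for all }t\in2^{\mathbb Z}\,.
\end{equation}
For each $t\in2^{\mathbb Z}$ choose cylinders which approximate $E_{X_i,r_i}$ in $B_t$ optimally up to $o(\eps_i)$. Any two of these sequences have axes at an angle $O(\eps_i)$. We rotate the coordinates so that the axis for $t=1$ is $\R^k$, and we tilt the other cylinders onto this axis. This gives cylinders $Z_i^t=G_i^t\times\R^k$ with $(F_i-Z_i^t)/\eps_i\to u^t$ in $B_t$. The differences $u^t-u^{t'}$ do not depend on $y$. The traces of the fields $u^t$ therefore define analytic functions $a_j$ on all of $\R^k$, up to additive constants.

\begin{lemma}[Excess and traces]\label{L:tr}
In this situation the following hold.
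\begin{enumerate}
\item[\rm i)] Let $l\ge1$, and let $l\ge2$ if $j\in J$. Then for all $t\in2^{\mathbb Z}$,
\[
 |\nabla^la_j|\le C_{j,l}\,t^{1-\gamma_j-l}\,\omega(t)\qquad\text{on }B^k_{t/(2R_0)}\,.
\]
\item[\rm ii)] If $a_j$ is affine for $j\in J$ and constant for $j\notin J$, then $D(X_i,tr_i)=o(\eps_i)$ for every $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivatives in i) are not affected by the tilt. By scaling we may take $t=R_0$. The limit $u$ relative to the untilted cylinders satisfies $\int_{Q_1\cap\{|x|<r\}}|u|\le Cr^4\omega(t)$ by \eqref{E:nc}. Since $\gamma_j\ge-\frac52$, its coefficients obey
\[
 \iint|v_j|\,r^{1+2\mu_j}\,dr\,dy\le C_j\int_{Q_1}|u|\,|x|^{\gamma_j}\le C_j\,\omega(t)\,.
\]
Now i) follows from Lemma \ref{L:rem}, where $v_0$ absorbs the term $b\,\Phi_{\mu_1}$.

In ii), a common tilt of all cylinders makes every $a_j$ constant. Regular solutions are determined by their traces, so each $u^t$ is then independent of $y$. Fix $t$. Comparing $Z_i^t$ with $Z_i^{t'}$ for large $t'$, we see that $(F_i-Z_i^t)/\eps_i$ converges in $B^8_{t/2}\times B_T^k$ for every $T$, with a limit independent of $y$. As $t$ is arbitrary, Lemma \ref{L:real} gives the claim.
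\end{proof}

\subsection{Rectifiability with the optimal exponent}

Fix $\sigma\in(0,1-\alpha)$ such that $1-\sigma\ne\gamma_j+l$ for all integers $j\ge1$ and $l\ge0$. We first show that the rescalings of $E$ at two singular points can move apart only very slowly.

\begin{prop}[Slow separation]\label{P:sep}
There are $C,r_*>0$ such that, for all $X,X'\in A_1\cap B_{r_*}(X_0)$, the function $N(r):=|(E_{X,r}\sd E_{X',r})\cap B_1|+D(X,r)$ satisfies
\[
 N(r)\le C\Big(\frac Rr\Big)^\sigma\big(N(R)+R^\alpha\big)\qquad\text{for }0<r\le R\le r_*\,.
\]
\end{prop}

\begin{proof}
Otherwise there are $X_i,X_i'\to X_0$ and $r_i\le R_i\to0$ for which the inequality fails with $C=i$. We may assume that $r_i$ maximizes $r^\sigma N(r)$ on $(0,R_i]$ up to a factor $2$. Put $\eps_i:=N(r_i)$. Then $\eps_i\to0$ by (A), and $r_i^\alpha=o(\eps_i)$. The trivial bound $N(r)\le(R/r)^nN(R)$ gives $r_i/R_i\to0$. Hence $N(tr_i)\le2t^{-\sigma}\eps_i$ for each $t>0$ and large $i$.

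Thus \eqref{E:om} holds with $\omega(t)=2t^{-\sigma}$. Letting $t\to0$ or $t\to\infty$ in Lemma \ref{L:tr} i), we see that all the derivatives listed there vanish at $0$. By analyticity and part ii), $D(X_i,tr_i)=o(\eps_i)$ for all $t$. Since $D(X_i',\cdot)\le N$, the same is true at $X_i'$.

Let $(E_{X_i',r_i}-E_{X_i,r_i})/\eps_i\to w$. No mass is lost on the axis, by \eqref{E:nc} for each of the two sets. So
\[
 \int_{B_1}|w|=1\,,\qquad\int_{B_t}|w|\le2t^{n-\sigma}\quad\text{for all }t>0\,.
\]
On every ball, $w$ is a limit of differences of cylinders. Hence $w=w_0(x)+\nu\cdot By$. The bound for large $t$ gives $B=0$. The Fourier coefficients of $w_0$ are combinations of $|x|^{-5/2\pm\mu_j}$, with a logarithm if $\mu_j=0$. None of these exponents equals $1-\sigma$, so the bound for large and small $t$ gives $w_0=0$. This is a contradiction.
\end{proof}

\begin{theo}[Optimal regularity of the singular set]\label{T:main}
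Let $n\ge9$, and let $E$ have locally finite perimeter in the open set $U\subseteq\R^n$. Assume one of the following.
\begin{enumerate}
\item[\rm i)] $E$ has variational mean curvature $H\in L^p(U)$ in $U$ with $8<p<\infty$, and $\alpha=\frac{p-8}{p+1}$.
\item[\rm ii)] $\alpha\in(0,1)$, and $\Psi(E,B_r(X))=O(r^{n-1+2\alpha})$ as $r\to0$ for $\Hm^{n-8}$-a.e.\ $X\in U$.
\end{enumerate}
Then $\Sing E$ is $(n{-}8)$-rectifiable of class $C^{1,\alpha}$. Moreover, at $\Hm^{n-8}$-a.e.\ $X\in\Sing E$ the tangent cone is unique and $D(X,r)=O(r^\alpha)$.
\end{theo}

\begin{proof}
In both cases $\Hm^k$-a.e.\ point is an $\alpha$-point; in case i) this is Lemma \ref{L:exp}. By Section \ref{S:rect} it suffices to treat the set $A_1$ and the point $X_0$ fixed above.

\medskip
\emph{Step 1. Blow-up at a worst scale.} Suppose that $r^{-\alpha}D(X_0,r)$ is unbounded. Then there are $r_i\to0$ such that $\eps_i:=D(X_0,r_i)$ satisfies $r_i^\alpha=o(\eps_i)$ and
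\[
 D(X_0,tr_i)\le2t^\alpha\eps_i\qquad\text{for }1\le t\le r_*/r_i\,.
\]
So \eqref{E:set} and \eqref{E:om} hold with $X_i=X_0$ and $\omega(t)=2\max\{t^\alpha,t^{-n}\}$. Let $t\to\infty$ in Lemma \ref{L:tr} i). Since $\alpha<1$, we find that $a_j$ is affine for $j\in J$ and constant whenever $\gamma_j>\alpha$.

\medskip
\emph{Step 2. The remaining traces.} Fix $\bar y\in\R^k$ and $u=u^t$ with $t$ large. By (C) there are $X_i'\in A_1$ such that, in the rotated coordinates, $(X_i'-X_0)/r_i=(x_i,y_i)\to(0,\bar y)$. Put $\eps_i':=\eps_i+|x_i|$. We may assume that $\eps_i/\eps_i'\to\lambda$ and $x_i/\eps_i'\to\xi$, where $\lambda+|\xi|=1$. The set $E_{X_i',r_i}$ is a translate of $E_{X_0,r_i}$, and $Z_i^t$ is invariant in $y$. Therefore the function $N$ of the pair $X_0,X_i'$ satisfies $N(r_i)=O(\eps_i')$, and
\[
 (E_{X_i',r_i}-E_{X_0,r_i})/\eps_i'\to w:=\lambda\big(u(x,y+\bar y)-u(x,y)\big)-\nu\cdot\xi\,.
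\]
The constant source cancels, so all coefficients of $w$ are regular. Proposition \ref{P:sep} gives $\int_{B_s}|w|\le Cs^{n-\sigma}$ for $s\le1$. Hence the $j$-th trace of $w$ vanishes at $0$ whenever $\gamma_j<1-\sigma$.

If $\lambda=0$, this gives $\xi=0$, which is absurd. So $\lambda>0$, and $a_j(\bar y)=a_j(0)$ for all $j\notin J$ with $\gamma_j\le\alpha$. As $\bar y$ is arbitrary, Lemma \ref{L:tr} ii) now yields $D(X_0,r_i)=o(\eps_i)$, a contradiction. Thus $D(X_0,r)=O(r^\alpha)$.

\medskip
\emph{Step 3. Tangent paraboloids and conclusion.} Choose cylinders which approximate $E_{X_0,r}$ up to $Cr^\alpha$. For comparable radii their axes form an angle $O(r^\alpha)$, and the axes tend to $\R^k$. Summing a geometric series, we may take all axes equal to $\R^k$. We claim that
\begin{equation}\label{E:par}
 \dist(X'-X_0,\R^k)\le C|X'-X_0|^{1+\alpha}\qquad\text{for }X'\in A_1\,.
\end{equation}
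Otherwise there are $X_i'\in A_1$ with $r_i:=|X_i'-X_0|\to0$ such that $(X_i'-X_0)/r_i=(x_i,y_i)$ satisfies $r_i^\alpha=o(|x_i|)$. By (A), the limit of $(x_i,y_i)$ is a translation which preserves $\bC$, so $x_i\to0$. We repeat Step 2 with $\eps_i'=|x_i|$. This gives $w=-\nu\cdot\xi$ with $|\xi|=1$, contrary to Proposition \ref{P:sep}.

So \eqref{E:par} holds at $\Hm^k$-a.e.\ $X_0\in A_1$, with a plane and a constant depending on $X_0$. A set of finite $\Hm^k$-measure with this property is $k$-rectifiable of class $C^{1,\alpha}$ by \cite[Theorem 1.1]{DI}.
\end{proof}

\section{Sharp counterexamples}

\subsection{Bending the Simons cylinder}

We use the following criterion \cite[Proposition 4.1]{SS}. Let $E$ be open with finite perimeter in $U$, and let $\Gamma\subseteq U$ be relatively closed and $\Hm^{n-1}$-null. If $V$ is a continuous $W^{1,1}$ vector field on $U\setminus\Gamma$ with $|V|\le1$ and $V=\nu$ almost everywhere on $U\cap\partial^*E$, then $\dv V$ is a variational mean curvature of $E$ in $U$.

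\begin{prop}[Prescribed singular sets]\label{P:ex}
Let $f\colon\R\to\R$ be continuous and $\beta_j\to0$. Suppose that on each interval of length $2^{-j}$ the function $f$ differs from an affine function by at most $\beta_j2^{-j}$, and that its graph over $[-2,2]$ is covered by $N_j$ discs of radius $2^{-j}$. Let $\Gamma:=\{(f(y_1)e_1,y):y\in\R^k\}$, and let $U:=\{\dist(\cdot,\Gamma)<r_0,\ |y|<1\}$ with $r_0$ small. Then there is a set $E$ with $\Sing E=\Gamma\cap U$ and with a variational mean curvature $H$ in $U$ such that
\[
 \int_U|H|^p\,dX\le C_p\sum_jN_j\,\beta_j^{p+1}\,2^{j(p-9)}\qquad\text{for all }p\in[1,\infty)\,.
\]
\end{prop}

\begin{proof}
\emph{Step 1. A strict sub-calibration.} Write $x=(x',x'')\in\R^4\times\R^4$, $s=|x'|$, $t=|x''|$, and $K=\{s<t\}$. The unit vector field
\[
 g(x):=(s^5+t^5)^{-1/2}\big(s^{3/2}x',\,-t^{3/2}x''\big)
\]
is $C^1$ away from $0$ and extends the outer normal of $K$. We compute
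\[
 (s^5+t^5)^{3/2}\dv g=3\big(s^{13/2}-t^{13/2}\big)-\tfrac{11}2(st)^{3/2}\big(s^{7/2}-t^{7/2}\big)\,.
\]
For $s=e^w$ and $t=e^{-w}$ with $w\ge0$, the right-hand side is $6\sinh\frac{13w}2-11\sinh\frac{7w}2$. This is at least $\frac1{13}\sinh\frac{13w}2$, because $\sinh\frac{7w}2\le\frac7{13}\sinh\frac{13w}2$. By homogeneity and symmetry,
\begin{equation}\label{E:sub}
 \operatorname{sgn}(s-t)\dv g\ge c\,|s-t|\,|x|^{-2}\,.
\end{equation}

\medskip
\emph{Step 2. Coordinates around $\Gamma$.} Let $d$ be the signed distance from the graph of $f$ in the $(x_1,y_1)$-plane. Let $\varrho\le\dist(\cdot,\Gamma)$ be a regularized distance from $\Gamma$. Define $T_1(X)$ as the radial mollification of $d$ with radius $\varrho(X)$, evaluated at $(x_1,y_1)$. Put $T:=(T_1,x_2,\dots,x_8)$ on $U\setminus\Gamma$ and $E:=T^{-1}(K)$.

Consider a point of the shell $U_j:=U\cap\{2^{-j-6}<\dist(\cdot,\Gamma)\le2^{-j-5}\}$. On the disc of radius $2^{-j-4}$ around its projection to the plane, $d$ differs by at most $\beta_j2^{-j}$ from an affine function $\ell$ with $|\nabla\ell|=1$. Mollification preserves $\ell$. So at this point
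\[
 |\nabla^l(T_1-\ell)|\le C\beta_j2^{j(l-1)}\qquad\text{for }l=0,1,2\,.
\]
In particular, $|T|$ is comparable to $2^{-j}$, and $DT$ differs by $O(\beta_j)$ from a matrix with orthonormal rows. It follows that $\partial E$ is smooth away from $\Gamma$ and that all blow-ups on $\Gamma$ are rotations of $K\times\R^k$.

\medskip
\emph{Step 3. The curvature.} The unit field $V:=DT^{\mathsf T}g(T)/|DT^{\mathsf T}g(T)|$ extends the outer normal of $E$. On $U_j$ it satisfies $|DV|\le C2^j$ and
\[
 \dv V=(\dv g)(T)+O(\beta_j2^j)\,.
\]
As $|U_j|\le C2^{-7j}$, the set $E$ has finite perimeter and $V$ is in $W^{1,1}$. By the criterion above, $\dv V$ is a variational mean curvature of $E$. This property is preserved if we increase the function on $E$ and decrease it outside $E$. We may thus take $H:=\max\{\dv V,0\}$ on $E$ and $H:=\min\{\dv V,0\}$ on $U\setminus E$.

By \eqref{E:sub}, we have $|H|\le C\beta_j2^j$ on $U_j$, and $H$ vanishes unless $T$ lies within distance $C\beta_j2^{-j}$ of $\partial K$. This part of $U_j$ has volume at most $C\beta_jN_j2^{-9j}$. Summing over $j$ gives the claim.
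\end{proof}

\subsection{Optimality of the exponent and of the threshold}

\begin{theo}[Counterexamples for $\beta>\frac{p-8}{p+1}$ and for $p=8$]\label{T:sharp}
Let $n\ge9$. In suitable bounded open sets $U\subseteq\R^n$ there exist
\begin{enumerate}
\item[\rm i)] for all $8<p<\infty$ and $\frac{p-8}{p+1}<\beta\le1$, a set with variational mean curvature in $L^p(U)$ whose singular set is not $(n{-}8)$-rectifiable of class $C^{1,\beta}$;
\item[\rm ii)] a set with variational mean curvature in $L^8(U)$ whose singular set is not $(n{-}8)$-rectifiable.
\end{enumerate}
\end{theo}

\begin{proof}
If $\Gamma\cap U$ in Proposition \ref{P:ex} is rectifiable, then the theorems of Sard and Fubini show that $f$ agrees with a $C^1$ function on a set of positive measure. If it is rectifiable of class $C^{1,\beta}$, the function can be taken in $C^{1,\beta}$.

For i), choose $\frac{p-8}{p+1}<\gamma<\beta$. By \cite[Appendix]{AS} there is $f\in C^{1,\gamma}(\R)$ which agrees with each $C^{1,\beta}$ function only on a null subset of $[-1,1]$. We can take $\beta_j=C2^{-j\gamma}$ and $N_j=C2^j$. The series in Proposition \ref{P:ex} converges because $\gamma(p+1)>p-8$.

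For ii), let
\[
 f(t):=\sum_{l\ge1}l^{-1/2}\,2^{-l}\sin(2^lt)\,,\qquad m_j(t):=\sum_{l\le j}l^{-1/2}\cos(2^lt)\,.
\]
Splitting the series at $l=j$, we find
\begin{equation}\label{E:zyg}
 |f(t+h)-f(t)-m_j(t)h|\le Cj^{-1/2}2^{-j}\qquad\text{for }|h|\le2^{-j}\,.
\end{equation}
Since $|m_j|\le2j^{1/2}$, we can take $\beta_j=Cj^{-1/2}$ and $N_j=Cj^{1/2}2^j$. Then $\int|H|^8\le C\sum j^{-4}<\infty$. If $f$ agreed with a $C^1$ function on a set of positive measure, then by \eqref{E:zyg} the sums $m_j$ would converge at the density points of this set. But a lacunary series which converges on a set of positive measure has square summable coefficients \cite[Chapter V, \S6]{Zyg}, whereas $\sum l^{-1}=\infty$.
\end{proof}

\end{document}
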